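\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\centerline{\bf Punctured Curves in the Plane}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}

\medskip

An algebraic curve admits an injective morphism to the plane after
finitely many of its points are removed. We prove that, for a very
general complex curve of genus $g$, the least number of points that
have to be removed is $\frac29g^2+O(g)$. No restriction is imposed on
the degree or on the singularities of the image. For an arbitrary curve
we give a lower bound in terms of its gonality and its number of moduli.

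\tableofcontents

\section{Introduction}

Let $R$ be a smooth complex projective curve of genus $g\ge2$. A
\textit{plane model} of $R$ is a morphism $\phi:R\to\PP^2$ that is
birational onto its image $\Gamma$. Put
$$
s(\phi)=\sum_{x\in\Gamma}\bigl(\#\phi^{-1}(x)-1\bigr),
\qquad s(R)=\min_\phi s(\phi).
$$
Then $s(R)$ is the least number of punctures after which $R$ has an
injective morphism to $\PP^2$.

Which punctured curves lie in the plane is an old problem. For one
puncture and closed embeddings in $\CC^2$ it was studied by Abhyankar
and Sathaye \cite{Sa}. The equality $s(R)=0$ means that $R$ has a
cuspidal plane model; for this question see \cite{P,Go}. The classical
nodal model of a general curve has about $\frac29g^2$ nodes
\cite{AC,EH}. However, a singular point with only one or two branches
can absorb arbitrarily many nodes, so a model of very high degree might
need far fewer punctures. We know of no lower bound for $s(R)$ in the
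literature that grows with $g$.

Here we show that the nodal model is asymptotically the best one. Let
$\mu(R)$ be the transcendence degree over $\mathbb Q$ of the field of
moduli of $R$. We call $R$ \textit{very general} if $\mu(R)=3g-3$. This
excludes countably many proper subvarieties of the moduli space.

In section \ref{r2} we estimate from below the singularities of a model
of $R$ that cannot be simplified by birational transformations. It
follows that a very general curve lying on a smooth rational surface
has self-intersection at most $-\frac29g^2+O(g)$. This strengthens the
fact that, for large $g$, such a curve does not move in a linear system
\cite{HM}.

In section \ref{r3} we estimate the same singularities from above in
terms of $s(\phi)$. This gives, for every curve $R$,
$$
s(R)\ge\tfrac1{18}\gon(R)\,(\mu(R)-g-19)-\tfrac73g ,
$$
where $\gon(R)$ is the gonality. In section \ref{r4} we prove the main
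result: $s(R)=\frac29g^2+O(g)$ for very general $R$.

The reduction of subsection \ref{r2.1} is the classical one of Noether
and Castelnuovo, in the form of Iitaka \cite{I}. The use of the normal
sheaf follows Arbarello and Cornalba \cite{AC}. The logarithmic
Bogomolov--Miyaoka--Yau inequality was applied to cuspidal curves in
\cite{MS,O,T}. To combine these tools we fix a number of singular points
proportional to $g$, namely the worst ones, and use the moduli of the
curve that remain.

One reason to study $s(R)$ is the problem of embedding open Riemann
surfaces in $\CC^2$ \cite{FW}. Our result shows how many punctures are
needed if one uses rational functions. It says nothing about
transcendental embeddings. For closed algebraic embeddings in $\CC^2$
it gives only a lower bound, which we do not claim to be sharp.

\section{Curves on rational surfaces}\label{r2}

In this section $S$ is a smooth projective rational surface,
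$C\subset S$ is a smooth curve isomorphic to $R$, and $\mu=\mu(R)$.

\subsection{Reduced models}\label{r2.1}

\begin{lemma}\label{l2.1}
There exist a birational morphism $\pi:S\to S_0$, where $S_0$ is $\PP^2$
or a Hirzebruch surface $\mathbb F_n$, and a rational number
$\theta\ge1$ with the following properties. Here $C_0=\pi(C)$ and
$K_0=K_{S_0}$.
\begin{itemize}
\item All multiplicities of $C_0$, including those at infinitely near
points, are at most $\theta$.
\item The class $C_0+\theta K_0$ is nef and has square zero.
\item The curve $R$ has a plane model of degree $3\theta$ or a map to
$\PP^1$ of degree $2\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
For a birational morphism $S\to\PP^2$ put $\theta=\frac13\deg C_0$. For
a birational morphism to $\mathbb F_n$ with a chosen ruling $F$ put
$\theta=\frac12C_0\cdot F$. In both cases $6\theta$ is an integer and
$\theta\ge1$. Choose a morphism with the least $\theta$ and, among
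these, one with the least arithmetic genus of $C_0$.

Suppose that a point of $C_0$ has multiplicity $m>\theta$. Since $C$ is
smooth, $\pi$ factors through the blow-up of this point. If $S_0=\PP^2$,
this blow-up has the value $(3\theta-m)/2<\theta$. If $S_0=\mathbb F_n$,
we contract the strict transform of the fibre through the point. This
preserves $\theta$ and replaces $m$ by $2\theta-m<m$, so it lowers the
arithmetic genus. Both cases are impossible. Multiplicities do not
increase under blow-ups, so the first property holds.

On $\PP^2$ we have $C_0+\theta K_0\equiv0$. On $\mathbb F_n$ we have
$C_0+\theta K_0\equiv\beta F$ with $\beta=C_0\cdot\Sigma+\theta(n-2)$,
where $\Sigma$ is a section with $\Sigma^2=-n$. If $\beta<0$, then
$n\le1$. For $n=0$ the other ruling gives a smaller $\theta$, and for
$n=1$ the contraction of $\Sigma$ does. Hence $\beta\ge0$.
\end{proof}

The last property gives $\theta\ge\frac13\gon(R)$. By the Brill--Noether
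theorem \cite{ACGH}, plane models of a very general curve have degree at
least $\frac23g+2$ and its pencils have degree at least $\frac12g+1$.
Therefore
\begin{equation}\label{bn}
\theta\ge\tfrac29g\quad\text{if $R$ is very general.}
\end{equation}

List the singular points of $C_0$, including the infinitely near ones,
as $p_1,p_2,\ldots$, so that their multiplicities satisfy
$m_1\ge m_2\ge\cdots$ and each point comes after the points over which
it lies. Continue the list by distinct smooth points of $C_0$, with
$m_i=1$. Let $S_r$ be the blow-up of $p_1,\ldots,p_r$ and let
$C_r\subset S_r$ be the strict transform of $C_0$. Put
$$
k=K_0^2\in\{8,9\},\qquad
\lambda_r=-K_{S_r}\cdot C_r=\lambda_0-\sum_{i\le r}m_i .
$$
Lemma \ref{l2.1} and its proof give $\lambda_0\ge k\theta$ and
$C_0^2=2\theta\lambda_0-k\theta^2$. For $i\le r$ we have
$m_r\le m_i\le\theta$, and so $m_i^2\le(\theta+m_r)m_i-\theta m_r$.
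Summing these inequalities we get, for $r\ge1$,
\begin{equation}\label{square}
C_r^2\ge m_r\theta(r-k)+(\theta+m_r)\lambda_r
+(\theta-m_r)(\lambda_0-k\theta).
\end{equation}
The last summand is non-negative. The genus formula reads
\begin{equation}\label{genus}
\sum_{i>r}m_i(m_i-1)=C_r^2-\lambda_r-2g+2 .
\end{equation}
We shall also use the number
\begin{equation}\label{defv}
v=\sum_{i\ge1}(m_i-1)-\lambda_0=\sum_{i>r}(m_i-1)-\lambda_r-r .
\end{equation}

\subsection{Deformations with fixed points}\label{r2.2}

Let $N_r$ be the normal sheaf of the map $R\to S_r$ modulo its torsion.
It is a line bundle of degree $2g-2+\lambda_r-z_r$, where $z_r$ is the
number of zeros of the differential of this map, counted with
multiplicities.

\begin{lemma}\label{l2.2}
The curve $C_r$ belongs to an equisingular family of curves on the fixed
surface $S_r$ whose normal displacements at $C_r$ form a subspace
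$V\subset H^0(R,N_r)$ of dimension at least $\mu-2r$. If $\mu-2r\ge1$,
then $\lambda_r\ge z_r+2-2g$. If $\mu-2r\ge g$, then $\lambda_r\ge0$.
\end{lemma}

\begin{proof}
The surface $S_0$ is defined over $\mathbb Q$. Hence $S_r$ is defined
over an algebraically closed field $L\subset\CC$ of transcendence degree
at most $2r$. Let $T$ be the smallest subvariety of the linear system
$|C_r|$ that is defined over $L$ and contains the point $[C_r]$. Then
$\dim T\ge\mu-2r$. The point $[C_r]$ lies in every non-empty open subset
of $T$ defined over $L$. So, near this point, $T$ is smooth and the
family is equisingular and has a simultaneous normalization.

A tangent vector to $T$ therefore defines a holomorphic section of
$N_r$. A non-zero vector defines a non-zero section, because the
corresponding variation of the equation does not vanish on $C_r$.
Finally, a line bundle with a non-zero section has non-negative degree.
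A line bundle with $g$ independent sections has degree at least $2g-2$,
by the theorems of Riemann--Roch and Clifford.
\end{proof}

Take $r=\lfloor(\mu-g)/2\rfloor$ and suppose that $r\ge1$. Then
$\lambda_r\ge0$. From (\ref{square}) and (\ref{genus}) we obtain
$$
\sum_{i>r}(m_i-1)\ge\frac1{m_r}\sum_{i>r}m_i(m_i-1)
\ge\theta(r-k)+\lambda_r-2g .
$$
Since $r\le g$, formula (\ref{defv}) gives
\begin{equation}\label{lowv}
v\ge\theta(r-9)-3g .
\end{equation}
We also have $C^2=2g-2-K_S\cdot C\le 2g-v$. For a very general curve
$r=g-2$, and (\ref{bn}) applies. Thus we have

\begin{theorem}\label{t2.1}
Let $C$ be a smooth very general curve of genus $g\ge11$ on a smooth
projective rational surface. Then $C^2\le-\frac29g(g-11)+5g$.
\end{theorem}

The nodal model shows that the order $g^2$ is correct.

\section{Complements of plane curves}\label{r3}

Fix a plane model $\phi$ with image $\Gamma$ and put $s=s(\phi)$. Let
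$\sigma:S\to\PP^2$ be a sequence of blow-ups over points of $\Gamma$
such that the reduced curve $D=\sigma^{-1}(\Gamma)$ has simple normal
crossings. Let $C$ be the strict transform of $\Gamma$. We apply
section \ref{r2} to the pair $(S,C)$. The curve $D$ is connected, the
surface $U=S\setminus D=\PP^2\setminus\Gamma$ is affine, and
$$
p_a(D)=g+s,\qquad e(U)=1+2g+s,
$$
where $e$ is the topological Euler characteristic.

We use the following case of the logarithmic Bogomolov--Miyaoka--Yau
inequality \cite{Mi}, \cite[Theorem 0.1]{L}. Let $(X,B)$ be a projective
log canonical surface pair with $B$ reduced and $X\setminus B$ smooth.
If a positive multiple of $K_X+B$ is effective, then
\begin{equation}\label{bmy}
(K_X+B)^2\le3e(X\setminus B).
\end{equation}
Effectivity is automatic below, since $h^0(K_S+C)=g$.

\subsection{The first inequality}\label{r3.1}

\begin{lemma}\label{l3.1}
One has $v\le3s+4g$.
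\end{lemma}

\begin{proof}
Run the logarithmic minimal model program for $(S,D)$. It ends with a
pair $(X,B)$ such that $K_X+B$ is nef. The curve $C$ is not rational and
is never contracted. So at each step the boundary $B'$ is the image of
the connected set $D$.

We claim that the complement of $B'$ is an open subset of $U$ and that
its Euler characteristic does not increase. The contraction of a
component of $B'$ does not change the complement. Let a curve
$A\not\subset B'$ be contracted. It meets $B'$, because $U$ contains no
complete curves. Moreover $(K+B'+A)\cdot A<0$. In the adjunction formula
on the normalization of $A$, every point over $A\cap B'$ or over a
singular point of $A$ contributes at least $1$ to the different. Hence
$A\setminus B'\cong\CC$, and the contraction removes this line from the
complement. This proves the claim. By (\ref{bmy}),
$$
\vol(K_S+D)=(K_X+B)^2\le3e(U).
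$$

Let $\tilde S$ be the blow-up of all $p_i$ with $m_i\ge2$ and let
$\tilde C$ be the strict transform of $C_0$. The morphism $\pi$ factors
through $\tilde S$, and $K_S+D$ exceeds the pull-back of
$K_{\tilde S}+\tilde C$ by an effective divisor. The square of an
effective class is at most its volume. Therefore
$$
2g-2+k+v=(K_{\tilde S}+\tilde C)^2\le3(1+2g+s).\qedhere
$$
\end{proof}

Together with (\ref{lowv}) this gives, for
$r=\lfloor(\mu-g)/2\rfloor\ge1$,
\begin{equation}\label{rough}
\theta(r-9)\le3s+7g .
\end{equation}
Since $\theta\ge\frac13\gon(R)$, we have proved the following statement.
It is trivial if $\mu\le g+19$.

\begin{theorem}\label{t3.1}
For every curve $R$ of genus $g\ge2$,
$$
s(R)\ge\tfrac1{18}\gon(R)\,(\mu(R)-g-19)-\tfrac73g .
$$
\end{theorem}

Large gonality alone does not give a quadratic bound. The Du Val curves
of \cite{ABFS} are Brill--Noether general and have plane models with
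$s(\phi)\le9g$.

\subsection{The second inequality}\label{r3.2}

The map $\sigma\pi^{-1}:S_0\dashrightarrow\PP^2$ can separate branches
of $C_0$. To do so it has to contract curves of $S_0$, and we need
control of these curves. Let $\Delta$ be the union of the components of
$\pi(D)$ other than $C_0$.

Starting from $S_0$, blow up successively the points where the image of
$D$ does not have simple normal crossings. The morphism from $S$ is not
an isomorphism over such a point, so it factors through the blow-up. The
process ends with a factorization $S\to Y\to S_0$ such that the image
$B\subset Y$ of $D$ has simple normal crossings. All $p_i$ with
$m_i\ge2$ are among the centres.

For a centre $q$, let $m_q$ and $n_q$ be the multiplicities at $q$ of
the strict transforms of $C_0$ and $\Delta$. For a component $A$ of
$\Delta$, define $n_q(A)$ in the same way, and let $b(A)$ be the number
of common points of the strict transforms of $A$ and $C_0$ on $Y$. The
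number $s'=p_a(B)-g$ is the first Betti number of the dual graph of $B$.
Writing $x^+=\max(x,0)$, we therefore have
\begin{equation}\label{loops}
\sum_A(b(A)-1)^+\le s' .
\end{equation}
Also $s'\ge s$, because $p_a(D)=h^0(K_S+D)\le h^0(K_Y+B)=p_a(B)$.

\begin{lemma}\label{l3.2}
If $\theta\ge5$, then
$$
\sum_{i\ge1}(m_i-2)^++\frac14\sum_{1\le m_q\le\theta/4}n_q+(s'-s)
\le\lambda_0+s+\frac{s}{\theta-1}+4g .
$$
\end{lemma}

\begin{proof}
First let us show that $e(Y\setminus B)\le e(U)$. A fibre $Z$ of
$S\to Y$ that is not a point is a tree of rational curves. If it lies
over $Y\setminus B$, then $Z\subset U$ and $e(Z)>1$. Suppose that it
lies over $y\in B$. Since $D$ is connected, each connected component of
$Z\cap D$ meets the strict transform of a branch of $B$ at $y$. So the
number $c$ of these components is at most $2$. If $j$ curves of $Z$ are
not contained in $D$, then $e(Z\setminus D)=j+1-c$. This is
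non-negative, since $c=2$ implies $j\ge1$. Hence
$e(Y\setminus B)\le e(U)$, and (\ref{bmy}) gives
\begin{equation}\label{kup}
\kappa:=K_Y\cdot(K_Y+B)=(K_Y+B)^2-2p_a(B)+2\le3s-2s'+4g+5 .
\end{equation}

Now we compute $\kappa$ on $S_0$. Let $\varepsilon_q$ be the number of
earlier exceptional curves through $q$ that belong to the image of $D$,
increased by $1$ if the exceptional curve of $q$ does not belong to it.
Following the blow-ups one by one, we find
\begin{equation}\label{kform}
\kappa=k-\lambda_0+K_0\cdot\Delta+\sum_qw_q,
\qquad w_q=m_q+n_q+\varepsilon_q-2 .
\end{equation}
If $m_q=0$, then $w_q\ge0$, because the image of $D$ is singular at $q$.
If $m_q\ge2$, then $w_q\ge m_q-2+n_q$. If $m_q=1$, then
$w_q\ge\frac12n_q$, unless $n_q=1$ and $\varepsilon_q=0$. In that case
$w_q=0$, the two curves are tangent at $q$, and the next centre $q'$ on
them has $m_{q'}=n_{q'}=1$ and $w_{q'}\ge1$. Pairing $q$ with $q'$, we
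get
\begin{equation}\label{ones}
\sum_{m_q=1}w_q\ge\frac12\sum_{m_q=1}n_q .
\end{equation}

It remains to estimate $K_0\cdot\Delta$. For a component $A$ put
$$
\alpha(A)=-K_0\cdot A-\sum_{m_q>\theta/4}n_q(A),\qquad
M(A)=\sum_{m_q\le\theta/4}m_qn_q(A).
$$
The class $C_0+\theta K_0$ is nef and
$C_0\cdot A=\sum_qm_qn_q(A)+b(A)$. As all $m_q\le\theta$, it follows
that $\theta\alpha(A)\le M(A)+b(A)$. Since $\alpha(A)$ is an integer,
this implies $(\theta-1)\alpha(A)\le M(A)+(b(A)-1)^+$. We sum over $A$
and use (\ref{loops}) and $\theta\ge5$:
$$
-K_0\cdot\Delta\le\sum_{m_q>\theta/4}n_q
+\frac12\sum_{2\le m_q\le\theta/4}n_q+\frac14\sum_{m_q=1}n_q
+\frac{s'}{\theta-1}.
$$
With (\ref{kform}) and (\ref{ones}) this gives
$$
\sum_{i\ge1}(m_i-2)^++\frac14\sum_{1\le m_q\le\theta/4}n_q
\le\kappa-k+\lambda_0+\frac{s'}{\theta-1}.
$$
The lemma now follows from (\ref{kup}), $k\ge8$ and $s'\ge s$.
\end{proof}

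\section{Very general curves}\label{r4}

We keep the notation of section \ref{r3}. In the lemmas of this section
we assume that $R$ is very general, that $g$ is sufficiently large, and
that
\begin{equation}\label{small}
s\le\tfrac29g^2 .
\end{equation}
All constants implied by the symbol $O$ are absolute. In particular they
do not depend on the degree of $\Gamma$.

\subsection{The size of the reduced model}\label{r4.1}

\begin{lemma}\label{l4.1}
One has $\theta=O(g)$ and $\lambda_0=O(g)$.
\end{lemma}

\begin{proof}
The first bound follows from (\ref{rough}) and (\ref{small}). Put
$\ell=\lfloor(3g-4)/2\rfloor$ and $m=m_\ell$. By lemma \ref{l2.2},
$\lambda_\ell\ge-2g$. Lemmas \ref{l3.1} and \ref{l3.2} give
$$
\sum_{i>\ell}(m_i-1)\le3s+\lambda_\ell+O(g),\qquad
\sum_{i>\ell}(m_i-2)^+\le s+\lambda_\ell+O(g).
$$
For $i>\ell$ we have $m_i(m_i-1)\le(m-1)(m_i-2)^++2(m_i-1)$. Hence
$$
\sum_{i>\ell}m_i(m_i-1)\le(m+5)s+(m+1)\lambda_\ell+O(mg).
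$$
Comparing this with (\ref{square}) and (\ref{genus}), we get
$$
m\theta(\ell-k)+(\theta-2)\lambda_\ell+(\theta-m)(\lambda_0-k\theta)
\le(m+5)s+O(mg).
$$
By (\ref{bn}) and (\ref{small}), $s\le\theta g$. Therefore
$$
\Bigl(\frac m2-7\Bigr)\theta g+(\theta-m)(\lambda_0-k\theta)\le O(mg).
$$
The second summand is non-negative and $\theta\ge\frac29g$. So $m\le14$
for large $g$. The same inequality then gives $\lambda_0-k\theta=O(g)$.
\end{proof}

From now on $r=g-2$. By lemma \ref{l2.2}, $\lambda_r\ge0$. Thus
\begin{equation}\label{bounded}
m_r\le\lambda_0/r=O(1),\qquad\deg N_r=O(g),\qquad z_r=O(g).
\end{equation}
By (\ref{square}) and (\ref{genus}), the curve $C_r$ is still singular.
Hence $m_r\ge2$, and the morphism $Y\to S_0$ factors through $S_r$.

\subsection{Ordinary singular points}\label{r4.2}

A singular point is \textit{ordinary} if its branches are smooth and
have distinct tangents. We write $m_p$ for the multiplicity of $C_r$ at
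a point $p\in S_r$.

\begin{lemma}\label{l4.2}
The sum of $m_p-1$ over the ordinary singular points of $C_r$ is at
least $\frac29g^2-O(g)$.
\end{lemma}

\begin{proof}
Let $V$ be the space from lemma \ref{l2.2}, so that $\dim V\ge g+1$. Let
$\psi:R\to\PP(V^*)$ be the map that it defines after its base divisor is
removed. A very general curve has a simple Jacobian, and so it has no
map of degree greater than $1$ onto a curve of positive genus. If $\psi$
were not birational onto its image, we would therefore have
$\deg N_r\ge g\gon(R)\ge g^2/2$, contrary to (\ref{bounded}). So $\psi$
is birational onto its image, and Castelnuovo's bound \cite{ACGH} gives
\begin{equation}\label{cast}
p_a(\psi(R))\le\frac{(\deg N_r)^2}{2(g-1)}=O(g).
\end{equation}

Let $p$ be a singular point of $C_r$. Choose local coordinates $x,y$
centred at $p$ such that $\partial/\partial y$ is transversal to all the
branches. Near $p$ the curves of the family of lemma \ref{l2.2} are
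given by Puiseux series $y=y_j(x,t)$, $j=1,\ldots,m_p$, where $t$ is the
parameter and $t=0$ corresponds to $C_r$. By equisingularity, these
series are holomorphic in $t$ and $(x-a(t))^{1/m_p!}$, where $a$ is
holomorphic and $a(0)=0$, and
$$
y_i-y_j=(x-a(t))^{\tau_{ij}}\cdot(\text{a unit}),\qquad i\ne j .
$$
Fix a pair $i,j$ with the largest exponent $\tau_p=\tau_{ij}$. Then
$\tau_p\ge1$, with equality exactly when $p$ is ordinary.

In the frame $\partial/\partial y$, a section $\nu\in V$ is represented
on the $j$-th sheet by a derivative $\nu_j$ of $y_j$ with respect to $t$
at $t=0$. Hence $\nu_i-\nu_j$ has order at least $\tau_p-1$ in $x$. Let
$\beta_p$ be the degree of the part of the base divisor of $V$ lying
over $p$, and let $\nu^0\in V$ be general. For $f=\nu/\nu^0$, the
difference $f_i-f_j$ has order at least
$$
\omega_p=\tau_p-1-2\beta_p .
$$
These ratios are holomorphic at the points over $p$. So the same order
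bound holds for all polynomials in them, that is, for all regular
functions on the corresponding affine part of $\psi(R)$.

For functions on $R$, this order bound consists of at least $\omega_p$
independent conditions if the sheets $i$ and $j$ belong to different
branches: consider the germs equal to $x^l$ on one branch and to $0$ on
the other. If the sheets belong to one branch with parameter $u$, where
$x$ is a power of $u$, it consists of at least $\omega_p-1$ conditions:
consider the germs $ux^l$. The second case occurs for at most $z_r$
points $p$. Conditions for different $p$ involve disjoint sets of points
of $R$ and are independent. By (\ref{bounded}) and (\ref{cast}),
$$
\sum_p(\tau_p-1)\le p_a(\psi(R))-g+2\deg N_r+z_r=O(g).
$$

If $p$ is not ordinary, then $\tau_p-1\ge1/m_r!$. The points $p_l$ equal
or infinitely near to $p$ contribute to $\sum m_l(m_l-1)$ at most the
order of the discriminant, which is at most $m_r^2\tau_p$. Since
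$m_r=O(1)$, all non-ordinary points together contribute $O(g)$. Now
(\ref{square}), (\ref{genus}) and (\ref{bn}) give
$$
\sum_{p\ \mathrm{ordinary}}(m_p-1)
\ge\frac1{m_r}\sum_{l>r}m_l(m_l-1)-O(g)
\ge\tfrac29g^2-O(g).\qedhere
$$
\end{proof}

\subsection{Contracted curves}\label{r4.3}

\begin{lemma}\label{l4.3}
The number $h$ of components of $\Delta$ is $O(g)$.
\end{lemma}

\begin{proof}
Let $A_r\subset S_r$ be the strict transform of a component $A$. Lemmas
\ref{l3.2} and \ref{l4.1} give $s'=O(g^2)$ and
$\sum_{1\le m_q\le\theta/4}n_q=O(g^2)$. Since $m_r=O(1)$, we have
$m_r\le\theta/4$. Using (\ref{loops}), we get
\begin{equation}\label{total}
\sum_AC_r\cdot A_r=\sum_{q\ne p_1,\ldots,p_r}m_qn_q+\sum_Ab(A)
\le O(g^2)+h .
\end{equation}

Let $H$ be the pull-back of the class $C_0$ to $S_r$. It is nef, and
$H\cdot C_r=H^2\le2\theta\lambda_0=O(g^2)$. On the other hand
$C_r^2\ge\theta(r-k)$ by (\ref{square}). So, for an absolute rational
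constant $0<\epsilon<1$, the class $C_r-\epsilon H$ has positive square
and positive intersection with $H$. It is therefore big. The curves on
which it is negative are components of the negative part of its Zariski
decomposition. Their number is at most the Picard number of $S_r$, which
is at most $g$.

Every irreducible curve $A\subset S_0$, except the negative section, has
$-K_0\cdot A\ge2$ and hence $C_0\cdot A\ge2\theta$. Thus
$C_r\cdot A_r\ge2\epsilon\theta$ for all but at most $g+1$ components of
$\Delta$. By (\ref{total}), $2\epsilon\theta(h-g-1)\le O(g^2)+h$. The
lemma follows from (\ref{bn}).
\end{proof}

\subsection{The number of punctures}\label{r4.4}

\begin{theorem}\label{t4.1}
For a very general curve $R$ of genus $g$,
$$
s(R)=\tfrac29g^2+O(g).
$$
\end{theorem}

\begin{proof}
We may assume that $g$ is large. A general curve has a plane model of
degree $d=\lceil2g/3\rceil+2$ whose only singularities are nodes
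\cite{AC,EH}. For this model
$s(\phi)=\binom{d-1}2-g=\frac29g^2+O(g)$.

Now let $\phi$ be any plane model. We may assume (\ref{small}). Let
$\rho$ be the Picard number of $S$. The morphism $\pi$ contracts at most
$\rho-1$ curves. The curve $D$ has $\rho-1$ components besides $C$, and
$\pi$ contracts all but $h$ of them. So at most $h$ curves contracted by
$\pi$ are not contained in $D$.

Hence, for all but at most $h$ ordinary singular points $p$ of $C_r$,
the fibre of $S\to S_r$ over $p$ consists of curves contracted by
$\sigma$. This fibre is connected, so $\sigma$ maps it to a point.
Consequently the $m_p$ points of $R$ lying over $p$ have the same image
under $\phi$. For different $p$ these sets of points are disjoint. By
lemmas \ref{l4.2} and \ref{l4.3} and by (\ref{bounded}),
$$
s(\phi)\ge\sum_{p\ \mathrm{ordinary}}(m_p-1)-hm_r
\ge\tfrac29g^2-O(g).\qedhere
$$
\end{proof}

To map the nodal model to the affine plane it suffices to remove $d$
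further points. Thus we have

\begin{corollary}
Let $R$ be a very general curve of genus $g$. The least cardinality of a
finite set $Z\subset R$ such that two regular functions separate the
points of $R\setminus Z$ is $\frac29g^2+O(g)$. In particular, every
smooth closed algebraic curve in $\CC^2$ birational to $R$ has at least
$\frac29g^2-O(g)$ places at infinity.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{ABFS} E.~Arbarello, A.~Bruno, G.~Farkas, G.~Sacc\`a, Explicit
Brill--Noether--Petri general curves, Comment. Math. Helv. 91 (2016).

\bibitem{AC} E.~Arbarello, M.~Cornalba, Su una congettura di Petri,
Comment. Math. Helv. 56 (1981).

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris,
Geometry of algebraic curves, Vol.~I, Springer, 1985.

\bibitem{EH} D.~Eisenbud, J.~Harris, Divisors on general curves and
cuspidal rational curves, Invent. Math. 74 (1983).

\bibitem{FW} F.~Forstneri\v c, E.~F.~Wold, Bordered Riemann surfaces in
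$\CC^2$, J. Math. Pures Appl. 91 (2009).

\bibitem{Go} P.~G\"orlach, Injection dimensions of projective varieties,
preprint, 2019.

\bibitem{HM} J.~Harris, D.~Mumford, On the Kodaira dimension of the
moduli space of curves, Invent. Math. 67 (1982).

\bibitem{I} S.~Iitaka, Birational geometry of plane curves, Tokyo J.
Math. 22 (1999).

\bibitem{L} A.~Langer, Logarithmic orbifold Euler numbers of surfaces
with applications, Proc. London Math. Soc. 86 (2003).

\bibitem{MS} T.~Matsuoka, F.~Sakai, The degree of rational cuspidal
curves, Math. Ann. 285 (1989).

\bibitem{Mi} Y.~Miyaoka, The maximal number of quotient singularities on
surfaces with given numerical invariants, Math. Ann. 268 (1984).

\bibitem{O} S.~Yu.~Orevkov, On rational cuspidal curves, Math. Ann. 324
(2002).

\bibitem{P} R.~Piene, Cuspidal projections of space curves, Math. Ann.
256 (1981).

\bibitem{Sa} A.~Sathaye, On planar curves, Amer. J. Math. 99 (1977).

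\bibitem{T} K.~Tono, On the number of the cusps of cuspidal plane
curves, Math. Nachr. 278 (2005).

\end{thebibliography}

\end{document}
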